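# Vertex numbers of aspherical manifolds, tori and complex projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every triangulation of a closed aspherical $d$-manifold has at least $2^{d/2-1}$ vertices. The best previous bound, even for the torus, was $\exp(\Omega(\sqrt d))$. Our bound depends only on the homotopy type, and in that generality its base is optimal: the smallest simplicial complex homotopy equivalent to $T^d$ has $(\sqrt2+o(1))^d$ vertices. This disproves a conjecture of Lee, Lim and Nevo. We also triangulate $\mathbb{CP}^d$ with $\exp(O(\sqrt d))$ vertices, which is optimal up to the constant in the exponent.

## 1. Introduction

Let $\nu(X)$ be the least number of vertices of a simplicial complex homeomorphic to $X$. Requiring only a homotopy equivalence gives the *covering type* $\operatorname{ct}(X)\le\nu(X)$ of Karoubi and Weibel [KW]. Exact values are rare; a recent one is Chang's theorem $\nu(\mathbb{RP}^5)=24$ [C]. The underlying problem is how these numbers grow with the dimension, particularly for projective spaces and tori.

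### Previous results

Arnoux and Marin [AM] proved quadratic lower bounds. Adiprasito, Avvakumov and Karasev [AAK] found subexponential triangulations of $\mathbb{RP}^d$, improved in [FPP]. Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [FHMNV] recently proved $\nu(\mathbb{RP}^d)=\exp(\Theta(\sqrt d))$. They also proved the lower bound $\exp(\Omega(\sqrt d))$ for the covering type of $\mathbb{CP}^d$ and of closed aspherical $d$-manifolds. This left the gaps
$$
e^{\Omega(\sqrt d)}\le \operatorname{ct}(T^d)\le\nu(T^d)\le 2^{d+1}-1,
\qquad
e^{\Omega(\sqrt d)}\le\nu(\mathbb{CP}^d)\le e^{O(d\log d)}.
$$
The upper bounds are due to Kühnel and Lassmann [KL] and to Datta and Spreer [DS]. Lee, Lim and Nevo [LLN, Conjecture 4.1] conjectured that every complex with the cohomology ring of $T^d$ has at least $2^{d+1}-1$ vertices.

### New results

Let $D(K)$ be one plus the maximum degree of the graph of $K$. It is at most the number of vertices.

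**Theorem 1.** *Let $K$ be a finite aspherical simplicial complex whose fundamental group has cohomological dimension $d$. Then $D(K)\ge 2^{d/2-1}$. In particular, every triangulation of a closed aspherical $d$-manifold has at least $2^{d/2-1}$ vertices, and $\nu(T^d)=2^{\Theta(d)}$.*

**Theorem 2.**

*(a) If $K$ is finite and some product of $d$ classes in $H^1(K;\mathbb Q)$ is nonzero, then $D(K)\ge2^{(d-1)/2}$.*

*(b) For all large $d$, some simplicial complex homotopy equivalent to $T^d$ has at most $2^{d/2}e^{3\sqrt{d\log d}}$ vertices.*

*Consequently $\operatorname{ct}(T^d)=(\sqrt2+o(1))^d$.*

Thus the base in Theorem 1 is optimal, and the conjecture of [LLN] fails in all large dimensions. The complexes in (b) are not claimed to be manifolds. For triangulations of $T^d$ itself we prove exponential growth, but we do not determine the base, which lies between $\sqrt2$ and $2$.

**Theorem 3.** *For every $d\ge1$, $\nu(\mathbb{CP}^d)\le e^{14\sqrt d}$. With the lower bound of [FHMNV], this gives $\nu(\mathbb{CP}^d)=\exp(\Theta(\sqrt d))$.*

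Our lower bounds come from a theorem about all complexes of bounded degree. Let $R_k(K)$ be the Rips complex, whose simplices are the vertex sets of diameter at most $k$ in the graph metric of $K$.

**Theorem 4.** *For every $D\ge2$ there is $k\ge1$ with the following property. For every finite complex $K$ with $D(K)\le D$, the inclusion $K\to R_k(K)$ factors up to homotopy through a CW complex of dimension at most $2\log_2D+1$.*

From [FHMNV] we take the idea of bounding the Morse indices of an entropy functional by a trace estimate. Their functionals are defined on probability distributions on the vertices. Ours is defined on reversible Markov chains. It uses conditional entropy, which is controlled by the degree, and it treats the spectral gap as an extra variable.

Logarithms are natural unless indicated. Sections 4 and 5 can be read independently of the rest.

## 2. Proof of Theorem 4

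Treating components separately, we may assume that $K$ is connected and has at least two vertices. Let $V$ be its vertex set and $\varrho$ its graph metric.

### 2.1. Conditional entropy and the spectral gap

Let $\mathcal P$ be the set of symmetric $V\times V$ matrices $\pi$ with positive entries summing to $1$. Put $p_u=\sum_v\pi_{uv}$. We write $\mathbb E$ for expectation over a pair $(u,v)$ with law $\pi$. Norms, inner products and variances of functions on $V$ are taken in $L^2(p)$ unless stated otherwise. Define
$$
h(\pi)=-\sum_{u,v}\pi_{uv}\log\frac{\pi_{uv}}{p_u},
\qquad
M_{\pi,s}(f)=\tfrac12\mathbb E\,(f(u)-f(v))^2-s\operatorname{Var}f .
$$
Adding a constant to $f$ does not change $M_{\pi,s}(f)$. We regard $M_{\pi,s}$ as a quadratic form on the fixed space $\{f:\sum_vf(v)=0\}$, and compute its determinant using the standard inner product of $\mathbb R^V$. Let
$$
\Omega=\{(\pi,s)\in\mathcal P\times(0,1): M_{\pi,s}\text{ is positive definite}\}.
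$$
This is a bounded open subset of an affine space. On $\Omega$ the eigenvalues of $M_{\pi,s}$ lie in $(0,1]$, since $M_{\pi,s}(f)\le\sum_vf(v)^2$.

A tangent vector to $\mathcal P$ is a symmetric matrix $\xi$ with total sum zero. Put
$$
\dot p_u=\sum_v\xi_{uv},\qquad \ell_f(\xi)=\sum_u\dot p_uf(u).
$$
Let $A(\xi)$ be the second derivative of $-h$ in the direction $\xi$.

**Lemma 5.** *At any $(\pi,s)\in\Omega$, the form $A$ is positive definite, and for all $f$ and $\xi$,*
$$
\ell_f(\xi)^2\le\frac{2-s}{s}\,\operatorname{Var}(f)\,A(\xi).\tag{1}
$$

*Proof.* Write $\xi_{uv}=\pi_{uv}g(u,v)$, so that $g$ is symmetric and $\mathbb Eg=0$. Then
$$
A(\xi)=\sum_{u,v}\frac{\xi_{uv}^2}{\pi_{uv}}-\sum_u\frac{\dot p_u^2}{p_u}
=\mathbb E\,\big(g-\mathbb E[g\mid u]\big)^2 .
$$
If this vanishes, then $g$ depends only on $u$. By symmetry it is constant, hence zero.

For (1) we may assume that $f$ has mean zero. The operator $T\psi(u)=\mathbb E[\psi(v)\mid u]$ is self-adjoint. Positivity of $M_{\pi,s}$ says that its eigenvalues on mean-zero functions are less than $1-s$. So $f=\psi-T\psi$ for some $\psi$ of mean zero.

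By symmetry $\mathbb E[g\,\psi(u)]=\mathbb E[g\,\psi(v)]$, and therefore
$$
\ell_f(\xi)=\mathbb E[g\,f(u)]=\mathbb E\big[g\cdot(\psi(v)-T\psi(u))\big].
$$
The second factor has conditional mean zero given $u$, so we may replace $g$ by $g-\mathbb E[g\mid u]$. Moreover,
$$
\mathbb E\,(\psi(v)-T\psi(u))^2=\|\psi\|^2-\|T\psi\|^2
=\langle f,(I+T)(I-T)^{-1}f\rangle\le\frac{2-s}{s}\|f\|^2 .
$$
Cauchy–Schwarz gives (1). ∎

The substitution $f=\psi-T\psi$ is the classical martingale decomposition for Markov chains; compare [KV].

### 2.2. The function

We first fix constants that depend only on $D$. Put $n=\lfloor2\log_2D\rfloor+1$, and choose a real $m$ with $2\log_2D<m<n$. Since $\log D<\frac m2\log2$, there are $\gamma>0$ and $s_0\in(0,1)$ such that
$$
a:=\log D+2\gamma=\tfrac m2\log(2-s_0).
$$
Choose $0<\varepsilon<\gamma/2$ with $4\varepsilon s_0^{-3/2}\le1-m/n$. Set $r=1+a/\varepsilon$ and $k=2r$.

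The remaining constants may depend on $K$. Choose $b\ge2a|V|^2$ so large that $D+|V|e^{-b/2}\le De^\gamma$. Put
$$
\beta(\pi)=\sum_{\varrho(u,v)>1}\pi_{uv},\qquad J(\pi)=\sum_{u,v}p_up_v\,\varrho(u,v).
$$
On $\Omega$ define $G=F+\delta B$, where $\delta>0$ is chosen below and
$$
\begin{aligned}
F&=-h+b\beta+\varepsilon J+\tfrac m2\log(2-s),\\
B&=-\log\det M_{\pi,s}-\log(1-s)-\sum_{u,v}\log\pi_{uv}.
\end{aligned}
$$
Every term of $B$ is nonnegative.

**Lemma 6.** *The set $\{G\le\gamma\}$ is compact. On it,*
$$
s\ge s_0,\qquad J\le r-1,\qquad \mathbb E\,\varrho(u,v)^2\le2.\tag{2}
$$

*Proof.* For a probability vector $q$ and reals $c_v$, Jensen's inequality gives
$$
-\sum_v q_v(\log q_v+c_v)\le\log\sum_v e^{-c_v}.
$$
Apply this to $q_v=\pi_{uv}/p_u$, with $c_v=b/2$ if $\varrho(u,v)>1$ and $c_v=0$ otherwise. Averaging over $u$ gives $h\le\frac b2\beta+\log D+\gamma$. Hence $G\le\gamma$ implies
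$$
\tfrac b2\beta+\varepsilon J+\tfrac m2\log(2-s)\le a .
$$
All three terms are nonnegative. So $s\ge s_0$, $J\le r-1$ and $\beta\le|V|^{-2}$. Since $\varrho\le|V|$, this proves (2).

As $F$ is bounded below, $B$ is bounded on $\{G\le\gamma\}$. Thus $s$, $1-s$, all $\pi_{uv}$ and all eigenvalues of $M_{\pi,s}$ are bounded away from zero there. Compactness follows. ∎

**Lemma 7.** *At each critical point of $G$ in $\{G\le\gamma\}$, the Hessian is positive definite on a subspace of codimension at most $n$.*

*Proof.* Let $(f_j)$ be a basis that is orthonormal for $M=M_{\pi,s}$. The equation $\partial G/\partial s=0$ reads
$$
\delta\sum_j\operatorname{Var}f_j+\frac{\delta}{1-s}=\frac{m}{2(2-s)}.\tag{3}
$$
Now keep $s$ fixed, and let primes denote derivatives in a direction $\xi$ tangent to $\mathcal P$.

*The determinant term.* The only part of $M(f)$ that is not linear in $\pi$ is $s(\sum_u p_uf(u))^2$. So $M''(f)=2s\,\ell_f(\xi)^2$, and
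$$
(-\delta\log\det M)''=\delta\operatorname{tr}\big((M^{-1}M')^2\big)-\delta\operatorname{tr}(M^{-1}M'')\ge-Q(\xi),
$$
where $Q(\xi)=2s\delta\sum_j\ell_{f_j}(\xi)^2$. The trace of $\ell_f^2$ with respect to the inner product $A$ is $\max_{\xi\neq0}\ell_f(\xi)^2/A(\xi)$. By (1) and (3),
$$
\operatorname{tr}_AQ\le2(2-s)\,\delta\sum_j\operatorname{Var}f_j<m.\tag{4}
$$

*The term $J$.* Put $\phi(u)=\dot p_u/p_u$. This function has mean zero and $\ell_\phi(\xi)=\|\phi\|^2$. Thus (1) gives $\|\phi\|^2\le2A(\xi)/s$.

For each vertex $w$, positivity of $M$, the triangle inequality and (2) give $\operatorname{Var}\varrho(w,\cdot)\le1/s$. Hence $|\sum_v\dot p_v\varrho(w,v)|\le s^{-1/2}\|\phi\|$. Also $\sum_w|\dot p_w|\le\|\phi\|$. Therefore
$$
|J''|=2\Big|\sum_{w,v}\dot p_w\dot p_v\varrho(w,v)\Big|\le2s^{-1/2}\|\phi\|^2\le4s_0^{-3/2}A(\xi).
$$

The term $-h$ contributes $A$, and the remaining terms are convex in $\pi$. By the choice of $\varepsilon$,
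$$
G''\ge\tfrac mnA(\xi)-Q(\xi).
$$
The form $Q$ is positive semidefinite, so by (4) at most $n-1$ of its eigenvalues with respect to $A$ are at least $m/n$. The Hessian is positive definite on the span of the other eigenvectors. Fixing $s$ adds one to the codimension. ∎

### 2.3. The factorization

View $x\in|K|$ as a probability vector on $V$. For small $\eta>0$ put
$$
\bar x_v=(1-\eta)x_v+\eta/|V|,\qquad \iota(x)=(\bar x\otimes\bar x,\,1-\eta).
$$
At $\iota(x)$ we have $M=\eta\operatorname{Var}$, so $\iota$ maps $|K|$ continuously into $\Omega$. Uniformly in $x$ as $\eta\to0$, we have $\beta=o(1)$ and $J\le1+o(1)$ at $\iota(x)$. Since $h\ge0$, this gives $F(\iota(x))\le\varepsilon+o(1)$.

Fix $\eta$ so that $F\circ\iota<\gamma/2$ and $1+\eta|V|\le r$. Then use compactness of $|K|$ to fix $\delta$ so that $G\circ\iota<\gamma/2$.

By Sard's theorem, adding a generic small linear function to $G$ gives a Morse function $\tilde G$ with $|\tilde G-G|<\gamma/8$. As the perturbation tends to zero, the critical points of $\tilde G$ in the compact set $\{G\le\gamma\}$ can accumulate only at critical points of $G$. The conclusion of Lemma 7 is an open condition. So for a small enough perturbation they all have index at most $n$.

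Choose a regular value $c\in(5\gamma/8,7\gamma/8)$ and put $Z=\{\tilde G\le c\}$. Then
$$
\iota(|K|)\subset Z\subset\{G\le\gamma\}.
$$
By Morse theory [M, §3], the compact set $Z$ has the homotopy type of a CW complex of dimension at most $n$.

For $(\pi,s)\in Z$, give each vertex $u$ the weight
$$
p_u\cdot\max\Big(0,\ r-\sum_vp_v\varrho(u,v)\Big).
$$
The weights sum to at least $r-J\ge1$. They are supported on the set $\{u:\sum_vp_v\varrho(u,v)\le r\}$, which has diameter at most $2r=k$ by the triangle inequality. Normalizing the weights defines a continuous map $Z\to|R_k(K)|$.

At $\iota(x)$, this set also contains the support of $x$, because $1+\eta|V|\le r$. So the composite $|K|\to Z\to|R_k(K)|$ is linearly homotopic to the inclusion. This proves Theorem 4. ∎

## 3. The lower bounds

**Proof of Theorem 2(a).** Integer multiples of the given classes define a map $f:|K|\to T^d$ that is affine on simplices and nonzero on $H^d(\,\cdot\,;\mathbb Q)$. Pull back the covering $x\mapsto jx$ of $T^d$ along $f$. This gives a finite cover $K_j$ of $K$ and a map $f_j:|K_j|\to T^d$.

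Finite covers induce injections on rational cohomology, so $f_j$ is nonzero on $H^d$. Also $D(K_j)=D(K)$, and $f_j$ sends edges to segments of length $O(1/j)$.

Let $k$ be given by Theorem 4 for $D=D(K)$; it does not depend on $j$. For large $j$, the vertices of each simplex of $R_k(K_j)$ map into a small ball. Then $f_j$ extends affinely over $R_k(K_j)$. It therefore factors up to homotopy through a complex of dimension at most $2\log_2D+1$. Hence $d\le2\log_2D+1$. ∎

**Proof of Theorem 1.** We may assume $d\ge1$. Let $\Gamma=\pi_1K$, let $X$ be the universal cover, and put $D=D(K)$. Then $X$ is contractible and $\Gamma$ is torsion-free.

We use standard facts from [Br, VIII.6–7]. The $\mathbb Z\Gamma$-module $H=H^d(\Gamma;\mathbb Z\Gamma)$ is nonzero and finitely generated. For every field $\mathbb F$,
$$
H^d_c(X;\mathbb F)\cong H^d(\Gamma;\mathbb F\Gamma)\cong H\otimes_{\mathbb Z}\mathbb F.
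$$
The module $H$ has a simple quotient, which is a vector space over some prime field $\mathbb F$. For this field $H^d_c(X;\mathbb F)\ne0$. (For a closed manifold, take $\mathbb F_2$ and use Poincaré duality.) All chains below have coefficients in $\mathbb F$.

Choose a finitely supported $d$-cocycle $\omega$ with nonzero class in $H^d_c(X;\mathbb F)$. By linear duality there is a possibly infinite $d$-cycle $z$ with $\langle\omega,z\rangle=1$. Fix a vertex $o$. Let $z_t$ be the part of $z$ on simplices whose vertices all lie within distance $t$ of $o$, where $t$ is a large integer. Then $\partial z_t$ is a $(d-1)$-cycle in a finite subcomplex $L_t$ whose vertices all have distance $t$ from $o$.

Suppose that $d-1>2\log_2D+1$. By Theorem 4, we have $\partial z_t=\partial c_t$ for a finite chain $c_t$ in $R_k(L_t)\subset R_k(X)$. Here $k$ is independent of $t$.

Since $\Gamma$ is torsion-free, it acts freely on the simplices of $R_k(X)$. There are finitely many orbits. Since $X$ is acyclic, the identity of $C_*(X)$ extends, one orbit at a time, to an equivariant chain map
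$$
\rho:C_*(R_k(X))\to C_*(X).
$$
As there are finitely many orbits, $\rho$ moves supports by a bounded distance. So for large $t$ we have $\langle\omega,\rho c_t\rangle=0$ and $\langle\omega,z_t\rangle=1$.

Thus $z_t-\rho c_t$ is a finite $d$-cycle on which the cocycle $\omega$ is nonzero. This contradicts contractibility of $X$. Hence $d\le2\log_2D+2$. ∎

## 4. Small homotopy tori

We prove Theorem 2(b). Throughout, $d$ is large. For a lattice $\Lambda\subset\mathbb R^d$, let
$$
\mathcal V=\{z:|z|<|z-\lambda|\text{ for all }\lambda\in\Lambda\setminus\{0\}\}
$$
be its open Voronoi cell. It is convex and symmetric, and it contains at most one point of each coset of $\Lambda$.

The base $\sqrt2$ arises because two random points of a high-dimensional unit ball are typically at distance about $\sqrt2$. The lattice in the next lemma is chosen as in lattice coding theory; compare [P].

**Lemma 8.** *There are a lattice $\Lambda$ of covolume $1$ and an open symmetric convex set $W\subset\mathcal V$, of volume*
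$$
w\ge\tfrac12d^{-9}\,2^{-d/2}e^{-\sqrt{4.5\,d\log d}},
$$
*such that for every $u\in W$,*
$$
\operatorname{vol}\{v\in W:u-v\notin\mathcal V\}\le d^{-8}w.\tag{5}
$$

*Proof.* Put $t=\sqrt{18\log d/d}$. Let $B'$ be the open ball about $0$ of volume $d^{-9}$, and let $B=(2+2t)^{-1/2}B'$. Then $\operatorname{vol}B\ge d^{-9}2^{-d/2}e^{-td/2}$.

Let $X,X'$ be independent uniform points of $B$. If $X-X'\notin B'$, the cosine of the angle between them is at most $-t$. By the standard bound for spherical caps, this has probability at most $e^{-dt^2/2}=d^{-9}$.

The function $f(y)=\Pr(X-X'\in y+B')$ has integral $d^{-9}$. Siegel's theorem [S] says that the average of $\sum_{\lambda\ne0}f(\lambda)$ over lattices of covolume $1$ equals $\int f$. Choose $\Lambda$ for which this sum is at most $d^{-9}$. A point of $B'$ lying in no other lattice translate of $B'$ belongs to $\mathcal V$. Hence $\Pr(X-X'\notin\mathcal V)\le2d^{-9}$.

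Define
$$
W=\{u\in B:\Pr(u-X\in\mathcal V)>1-\tfrac12d^{-8}\}.
$$
This set is open and symmetric. It is convex because, by Brunn–Minkowski, $\operatorname{vol}(B\cap(u+\mathcal V))^{1/d}$ is a concave function of $u$ on its support. Markov's inequality gives $w\ge(1-4/d)\operatorname{vol}B\ge\frac12\operatorname{vol}B$. This proves both the volume bound and (5).

Finally, if $u\in W$, then with positive probability both $u-X$ and $u+X$ lie in $\mathcal V$. So $u\in\mathcal V$. ∎

Take a maximal family of disjoint translates of $\frac1{2d}W$ in $\mathbb R^d/\Lambda$. Let $\mathcal N\subset\mathbb R^d$ be the set of all lifts of their centres. It has at most $(2d)^d/w=e^{O(d\log d)}$ orbits under $\Lambda$. By maximality, the sets $y+\frac1dW$ with $y\in\mathcal N$ cover $\mathbb R^d$.

**Lemma 9.** *There is a union $P$ of $N=\lceil d^2/w\rceil$ cosets of $\Lambda$ with the following property. For each $y\in\mathcal N$, some point $u(y)\in P\cap(y+(1-\frac2d)W)$ satisfies $u(y)-v\in\mathcal V$ for all $v\in P\cap(y+W)$.*

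*Proof.* Choose the $N$ cosets independently and uniformly, and fix $y$. Since $W\subset\mathcal V$, each coset has at most one point in $y+W$. It has one with probability $w$, and that point is then uniform.

The number of points of $P$ in $y+(1-\frac2d)W$ is binomial with mean at least $d^2/8$. By Chernoff's bound, it is at least $d^2/16$ except with probability at most $e^{-d^2/64}$.

Form a graph on $P\cap(y+W)$ by joining $u$ and $v$ when $u-v\notin\mathcal V$. If it has at least $d^2/16$ nonisolated vertices, it contains a forest with $j=\lceil d^2/32\rceil$ edges and at most $2j$ vertices.

A specified forest with $j$ edges on $i$ specified cosets occurs with probability at most $w^id^{-8j}$. This follows from (5) by integrating out one leaf at a time. Since $Nw\le2d^2$ and $2j\le d^2/4$, the probability that any such forest occurs is at most
$$
\sum_{i=1}^{2j}N^i(2j)^{2j}w^id^{-8j}\le2j\,4^{-j}.
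$$

So, except with probability $e^{-\Omega(d^2)}$, some point of $P$ in $y+(1-\frac2d)W$ is isolated in the graph. Take it as $u(y)$. A union bound over the $e^{O(d\log d)}$ orbits of $\mathcal N$ finishes the proof. ∎

**Proof of Theorem 2(b).** For $u\in P$ put $C_u=u+(1-\frac1d)W$. For $\sigma\subset P$ put $C_\sigma=\bigcap_{u\in\sigma}C_u$. Let $Y$ be the simplicial complex on $P$ whose simplices are the sets $\sigma$ with
$$
C_\sigma\ne\varnothing\qquad\text{and}\qquad u-v\in\mathcal V\ \text{ for all }u,v\in\sigma .
$$
Since $\mathcal V$ contains at most one point of each coset, the vertices of a simplex lie in distinct cosets. For the same reason, two simplices whose vertices lie in the same cosets differ by a lattice translation. So $\Lambda$ acts freely, and $Y/\Lambda$ is a simplicial complex with
$$
N\le2^{d/2}e^{3\sqrt{d\log d}}
$$
vertices. It remains to show that $Y$ is contractible, for then $Y/\Lambda$ is a $K(\mathbb Z^d,1)$.

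For $x\in\mathbb R^d$ let $\tau(x)=\{u(y):y\in\mathcal N,\ x\in y+\frac1dW\}$. If $x\in y+\frac1dW$, then $x\in C_{u(y)}$, and every $v\in P$ with $x\in C_v$ lies in $y+W$. By Lemma 9, it follows that $\tau(x)\in Y$ and
$$
\tau(x)\cup\sigma\in Y\quad\text{whenever }\sigma\in Y\text{ and }x\in C_\sigma.\tag{6}
$$
A partition of unity subordinate to the sets $y+\frac1dW$ gives a map $f:\mathbb R^d\to|Y|$ with $f(x)$ in the simplex $\tau(x)$.

Define $g:|Y|\to\mathbb R^d$ by sending the barycentre of each $\sigma$ to a point of $C_\sigma$ and extending linearly over the barycentric subdivision. By convexity, $g$ maps the simplex of a chain $\sigma_0\subset\dots\subset\sigma_i$ into $C_{\sigma_0}$.

By (6), both $fg$ and the identity map this simplex into the closed star of $\sigma_0$. These stars are contractible, and enlarging the chain can only enlarge the star. The carrier lemma gives $fg\simeq\mathrm{id}$. Since $fg$ factors through $\mathbb R^d$, the complex $Y$ is contractible. ∎

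## 5. Complex projective space

We prove Theorem 3. Put $n=d+1$. We first triangulate the space of moduli $(|z_1|:\dots:|z_n|)$ and then add the phases. The first step uses cographs, as does the construction for $\mathbb{RP}^d$ in [FHMNV]. The second is a periodic form of the Cayley trick [HRS].

### 5.1. The moduli

Write $S_x\subset\{1,\dots,n\}$ for the support of a vector $x$.

**Lemma 10.** *There is a finite geometric simplicial complex $\mathcal T$ in $\mathbb R^n_{\ge0}\setminus\{0\}$ such that:*

1. *$|\mathcal T|$ meets each ray of the orthant exactly once;*
2. *$S_a\cap S_{a'}\ne\varnothing$ for any two vertices $a,a'$ of a simplex;*
3. *$\sum_a10^{|S_a|}\le e^{14\sqrt d}$, where the sum is over all vertices.*

*Proof.* A cograph is a graph built from single vertices by disjoint unions and complementation. Induced subgraphs of cographs are cographs.

For any nonzero nonnegative weighting of the vertices of a cograph, every independent set $I$ of maximum weight meets every clique $C$ of maximum weight. This is clear for one vertex and is preserved by complementation. In a disjoint union, $C$ lies in one part, where the weighting is nonzero. The set $I$ restricts to a maximum-weight independent set of that part, so induction applies.

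For a cograph on $\{1,\dots,n\}$, form the Minkowski sum
$$
\mathcal Q=\operatorname{conv}\{\mathbf 1_I:I\text{ independent}\}+\operatorname{conv}\{\mathbf 1_C:C\text{ a clique}\},
$$
allowing empty sets. This polytope contains the coordinate vectors and is closed under decreasing coordinates within the orthant. So its facets not containing $0$ have nonnegative outer normals, and their union meets each ray once. Let $\mathcal T$ triangulate this union without new vertices.

Write each vertex as $a=\mathbf 1_{I_a}+\mathbf 1_{C_a}$, so that $S_a=I_a\cup C_a$. If $a,a'$ lie in one of these facets, then $I_a$ and $C_{a'}$ have maximum weight for its normal. They therefore meet, which proves property 2.

The sum in property 3 is at most $\alpha\kappa$, where $\alpha=\sum_I10^{|I|}$ and $\kappa=\sum_C10^{|C|}$. Let $G_0$ be one vertex, and let $G_{j+1}$ be the join of two copies of $G_j\sqcup G_j$. This is a cograph, and
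$$
\alpha_{j+1}\le2\alpha_j^2,\qquad\kappa_{j+1}\le4\kappa_j^2.
$$
Hence $8\alpha_j\kappa_j\le(8\cdot11^2)^{2^j}<e^{7\cdot2^j}$. The graph $G_j$ has $4^j$ vertices. Take the least $j$ with $4^j\ge n$, so that $2^j\le2\sqrt d$, and use an induced subgraph on $n$ vertices. ∎

### 5.2. The phases

For $x\in|\mathcal T|$, let $H_x$ be the space of vectors supported on $S_x$ with coordinate sum zero. For a vertex $a$, let $\Pi_a$ be the orthogonal projection onto $H_a$, and put $\Lambda_a=\Pi_a\mathbb Z^n$. This is a lattice in $H_a$. Each $y\in\Lambda_a$ is determined by the integers $y_i-y_j$ with $i,j\in S_a$.

If $x=\sum t_aa$ in barycentric coordinates, put $L_x=\sum t_a\Pi_a$. By property 2, the kernel of this positive semidefinite operator consists of the vectors constant on $S_x$. Its image is therefore $H_x$. Let
$$
E=\{(x,\xi):x\in|\mathcal T|,\ \xi\in H_x\},
$$
and let $\lambda\in10\mathbb Z^n$ act on $E$ by $(x,\xi)\mapsto(x,\xi+L_x\lambda)$. Define
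$$
\Phi(x,\xi)=\big[x_1e^{2\pi \mathrm i\theta_1/10}:\dots:x_ne^{2\pi \mathrm i\theta_n/10}\big],\qquad\text{where }L_x\theta=\xi .
$$
By property 1 and the description of $\ker L_x$, this is well defined and induces a bijection $E/10\mathbb Z^n\to\mathbb{CP}^d$.

**A polytopal subdivision of $E$.** For $\theta\in\mathbb R^n$ put
$$
f_a(\theta)=\max_{y\in\Lambda_a}\big(\langle\theta,y\rangle-\tfrac12|y|^2\big)=\tfrac12|\Pi_a\theta|^2+O(1).
$$
The maximizers are the points of $\Lambda_a$ nearest to $\Pi_a\theta$. For $\sigma\in\mathcal T$, let $C(\sigma,\theta)\subset E$ be the convex hull of the points $(a,y)$, where $a$ is a vertex of $\sigma$ and $y$ is a maximizer.

These cells cover $E$. Indeed, given $(x,\xi)\in E$ with $x=\sum t_aa\in\sigma$, consider the convex function $\sum t_af_a(\theta)-\langle\theta,\xi\rangle$. It depends only on the projection of $\theta$ to $H_x$ and grows quadratically there. At a minimum we have $\xi\in\sum t_a\partial f_a(\theta)$. Since $\partial f_a(\theta)$ is the convex hull of the maximizers, $(x,\xi)\in C(\sigma,\theta)$.

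Two cells meet in a common face. To see this, restrict both to the common face $\tau$ of their base simplices. Over $\tau$, the affine function $\langle\theta,\xi\rangle-\sum t_af_a(\theta)$ is at most $\frac12|y|^2$ at each point $(a,y)$, with equality exactly at the points defining $C(\tau,\theta)$. The difference of these functions for $\theta$ and $\theta'$ is thus nonnegative on $C(\tau,\theta)$ and nonpositive on $C(\tau,\theta')$. On either cell it vanishes exactly on the convex hull of their common defining points.

The group $10\mathbb Z^n$ permutes the cells affinely, sending $C(\sigma,\theta)$ to $C(\sigma,\theta+\lambda)$.

**An invariant triangulation.** Let $(a,y)$ be a vertex of $C(\sigma,\theta)$. Comparing $y$ with $y\pm\Pi_ae_i$ gives $|(\Pi_a\theta-y)_i|\le\frac12|\Pi_ae_i|^2<\frac12$. Hence
$$
|(\theta_i-\theta_j)-(y_i-y_j)|<1\qquad(i,j\in S_a).\tag{7}
$$
In particular, distinct vertices of a cell lie in distinct orbits of $10\mathbb Z^n$.

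Order the vertex orbits. Triangulate the cells and their faces inductively, coning the first vertex of each over its facets that do not contain that vertex. This gives an invariant triangulation $\tilde K$ of $E$, with at most $\sum_a10^{|S_a|-1}\le e^{14\sqrt d}$ vertex orbits.

**The quotient is simplicial.** Let $\{(a_l,y_l)\}_l$ and $\{(a_l,y_l+10\mu_l)\}_l$, with $\mu_l\in\Lambda_{a_l}$, be two simplices with the same vertex orbits. Let them lie in cells with parameters $\theta$ and $\theta'$, and put $\zeta=(\theta'-\theta)/10$. By (7),
$$
|(\zeta_i-\zeta_j)-(\mu_{l,i}-\mu_{l,j})|<\tfrac15\qquad(i,j\in S_{a_l}).
$$
Add a constant vector to $\zeta$ so that it vanishes at one index of $S=\bigcup_lS_{a_l}$. The sets $S_{a_l}$ meet pairwise, so each $\zeta_i$ with $i\in S$ is at distance less than $2/5$ from an integer $\lambda_i$. Put $\lambda_i=0$ outside $S$.

For $i,j\in S_{a_l}$, the integers $\lambda_i-\lambda_j$ and $\mu_{l,i}-\mu_{l,j}$ differ by less than $1$, so they are equal. Thus $\Pi_{a_l}\lambda=\mu_l$ for every $l$, and $10\lambda$ carries the first simplex to the second.

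It follows that $K=\tilde K/10\mathbb Z^n$ is a finite simplicial complex, and $\Phi$ induces a bijection $|K|\to\mathbb{CP}^d$.

**Continuity.** Consider a point $(x,\xi)$ with barycentric coordinates $s=(s_l)$ in a simplex $\{(a_l,y_l)\}_l$. The equation $L_x\theta=\xi$ says that $\theta$ minimizes
$$
q_s(\theta)=\sum_ls_l|\Pi_{a_l}\theta-y_l|^2 .
$$
Let $s'\to s$, and let $\theta'$ minimize $q_{s'}$. Then
$$
(1-o(1))\,q_s(\theta')\le q_{s'}(\theta')\le q_{s'}(\theta)\to q_s(\theta).
$$
Hence $\langle\theta'-\theta,L_x(\theta'-\theta)\rangle=q_s(\theta')-q_s(\theta)\to0$. So $\theta'\to\theta$ on $S_x$, modulo constants. The homogeneous coordinates outside $S_x$ tend to zero. Thus $\Phi$ is continuous on every closed simplex.

A continuous bijection from the compact space $|K|$ to $\mathbb{CP}^d$ is a homeomorphism. This proves Theorem 3. ∎
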